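\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\sa}{\mathrm{sa}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\gen}{\operatorname{gen}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\Hom}{\operatorname{Hom}}
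\numberwithin{equation}{section}
\title[Generators and UHF subalgebras]{Generators of simple
$C^*$-algebras containing a UHF algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that a simple separable unital $C^*$-algebra need not be
finitely generated even if it contains the universal UHF algebra, and
hence the Jiang--Su algebra, unitally. Any separable unital
$C^*$-algebra with a faithful hyperlinear trace can be prescribed as a
further subalgebra. For every irrational $\theta>0$ we also obtain an
example whose corner of trace $t$ needs exactly
$1+\lceil\theta/t^2\rceil$ self-adjoint generators.
\end{abstract}
\maketitle

\section{Introduction}

Kadison's problem list \cite{Kadison} includes the question whether a
von Neumann algebra with separable predual always has a single
generator. A positive answer was recently given by OpenAI
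\cite{OpenAI}. For simple separable unital $C^*$-algebras the same
question (\cite[Question 1.2]{TW}, \cite[Problem XCVI]{STW}) has a
negative answer, by an AH algebra of Elliott, Li, and Niu \cite{ELN1}.
It remains to decide which regularity properties guarantee a generator;
see \cite{BCC,Ma}.

Many of the positive results depend on dividing the unit into a large
number of equivalent pieces. A separable unital $C^*$-algebra is singly
generated if it absorbs an infinite-dimensional UHF algebra \cite{OZ} or
the Jiang--Su algebra $\cZ$ \cite{TW}. Elliott, Li, and Niu
\cite{ELN2} replaced absorption by a unital embedding of $\cZ$, assuming
strict comparison by tracial states. Their theorem leaves open whether
the embedding alone is enough. There is a precedent in the infinite
case: by a theorem of Kirchberg \cite[Theorem 2.4]{TW}, every separable
unital $C^*$-algebra containing $\mathcal O_\infty$ unitally is singly
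generated.

We show that an embedding of $\cZ$ is not enough, even for finite
generation of a simple algebra. Write $\gen(A)$ for the least number of
self-adjoint generators of $A$, so that single generation means
$\gen(A)\leq2$. Let $\cQ$ be the universal UHF algebra. If
$\cQ\subseteq A$ is unital and $t>0$ is rational, put $A^t=pM_m(A)p$,
where $p\in M_m(\cQ)$ is a projection of unnormalized trace $t$.

\begin{theorem}\label{thm:main}
Let $D$ be a separable unital $C^*$-algebra with a faithful hyperlinear
trace, and let $0<\theta\leq\infty$. There is a simple separable unital
$C^*$-algebra $A$, which has a tracial state and contains $D\otimes\cQ$
unitally, such that
\begin{equation}\label{eq:main}
 1+\frac{\theta}{t^2}\leq\gen(A^t)\leq2+\frac{\theta}{t^2}
\end{equation}
for every rational $t>0$. If $D=\C$, one can also arrange that the
inclusion $\cQ\subseteq A$ induces an isomorphism of Murray--von Neumann
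semigroups.
\end{theorem}

Taking $\theta=\infty$, or $\theta=g-\frac32$, gives the following
answer to the question above.

\begin{corollary}\label{cor:Z}
There is a simple separable unital $C^*$-algebra with a tracial state
which contains $\cQ$ and $\cZ$ unitally and is not finitely generated.
For each integer $g\geq2$ there is also such an algebra with $\gen(A)=g$
in place of the last property.
\end{corollary}

Among simple nuclear $\cZ$-stable algebras, Kirchberg's theorem accounts
for all subalgebras that force generation.

\begin{corollary}\label{cor:dichotomy}
Let $D$ be a simple separable unital nuclear $\cZ$-stable $C^*$-algebra.
The following are equivalent.
\begin{enumerate}
\item $D$ is purely infinite.
\item Every separable unital $C^*$-algebra containing $D$ unitally is
singly generated.
\item Every simple separable unital $C^*$-algebra containing $D$
unitally is finitely generated.
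\end{enumerate}
\end{corollary}

The argument consists of a construction and a dimension count. We adjoin
self-adjoint variables to a coefficient algebra containing
$D\otimes\cQ$. At each step the variables are given fixed values on one
more small corner. The values are chosen to witness the norm of one
polynomial, and this makes the limit simple
(Proposition~\ref{prop:construction}). The variables stay unrestricted
on corners whose traces decrease to a number $\lambda>0$. With $d$
variables, $\theta=d\lambda^2$.

In an $N\times N$ matrix model the variables retain at least
$\theta N^2$ real parameters. Conjugating a large fixed matrix
subalgebra gives almost $N^2$ more. A tuple of $g$ self-adjoint matrices
has only $gN^2$ parameters. If $g<1+\theta$, the Borsuk--Ulam theorem
produces two models which agree on the proposed generators. They differ
on a fixed finite set by an amount independent of $N$, so the tuple does
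not generate (Proposition~\ref{prop:lower}).

Several ingredients have earlier versions. Dimension counts for matrix
models go back to Voiculescu's free entropy; see \cite{Voiculescu} for
the topological form. The closest obstruction is that of Hayes
\cite{Hayes}, who used entropy methods to construct a $W^*$-bundle in
which no finite family of sections generates every fibre. Fixing a small
proportion of the coordinates at each step is how Lindenstrauss and
Weiss \cite{LW} obtain minimal systems of large mean dimension, and
small corners carrying finite-dimensional representations are used for
simplicity by Dadarlat \cite{Dadarlat}. The upper bound in
\eqref{eq:main} comes from the usual matrix encoding \cite{OZ,Nagisa}.
The factor $t^{-2}$ is the one found in \cite{DSSW} for Shen's generator
invariant of $\mathrm{II}_1$ factors \cite{Shen}.

Section~2 collects the notation and the matrix encoding, and Section~3
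contains two lemmas for the dimension count. The algebras are
constructed in Section~4. The lower bound is proved in Section~5.
Section~6 gives the upper bound, completes the proofs, and records what
is left open.

\section{Notation and preliminaries}

\subsection{Matrix entries and amplifications}
Write $\cQ_0=\bigcup_rQ_r$, where $Q_r\cong M_{r!}$ and the inclusions
are unital. The completion of $\cQ_0$ is $\cQ$, with trace $\tau$. For
each $r$, the algebra $Q_r'\cap\cQ_0$ contains projections of every
rational trace in $[0,1]$. Since $\cQ\cong\cQ\otimes\cZ$ \cite{JS},
there is a unital embedding $\cZ\to\cQ$.

Let $M_n$ be a unital subalgebra of a $*$-algebra $A$, with matrix units
$f_{ij}$. The \emph{entries} of $a\in A$ are
$a_{ij}=\sum_kf_{ki}af_{jk}$. They belong to $B=M_n'\cap A$, and
$a=\sum_{i,j}f_{ij}a_{ij}$. Thus $A=M_n\otimes B$. If $A$ is a
$C^*$-algebra, then
\begin{equation}\label{eq:entries}
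 \max_{i,j}\|a_{ij}\|\leq\|a\|\leq n\max_{i,j}\|a_{ij}\|.
\end{equation}

Projections over $\cQ$ with equal trace are equivalent, so $A^t$ is well
defined up to isomorphism. If $M_n\subseteq\cQ\subseteq A$ are unital
inclusions and $s=tn$ is an integer, then
\begin{equation}\label{eq:amplification}
 A^t\cong M_s(f_{11}Af_{11})\cong M_s(B).
\end{equation}
The matrix units of $M_s$ will be denoted by $e_{ij}$.

\subsection{Tracial ultraproducts}
Let $\tr$ denote the normalized trace on a matrix algebra. For positive
integers $m_\nu$ and a free ultrafilter $\omega$ on $\N$, the tracial
ultraproduct is
\[
 \cM=\prod_\nu M_{m_\nu}\Big/
 \Bigl\{(b_\nu):\lim_\omega\tr(b_\nu^*b_\nu)=0\Bigr\}.
\]
It is a finite factor, and hence a simple $C^*$-algebra. We allow
$m_\nu=1$ for all $\nu$, in which case $\cM=\C$. For fixed $N$, the
algebra $\cM\otimes M_N$ is the tracial ultraproduct of the algebras
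$M_{m_\nu}\otimes M_N$.

\begin{definition}
A unital $C^*$-algebra has a \emph{faithful hyperlinear trace} if it
embeds unitally into some such $\cM$.
\end{definition}

The following fact is standard; see \cite[II.8.5]{Blackadar}.

\begin{lemma}\label{lem:separable}
Every separable subset of $\cM$ lies in a simple separable unital
$C^*$-subalgebra of $\cM$.
\end{lemma}

\begin{proof}
Start with a separable unital subalgebra containing the subset, and
choose a countable dense set of its positive elements of norm one. For
each $b$ in this set, adjoin finitely many $v_i\in\cM$ with
$\sum_iv_i(b-\frac12)_+v_i^*=1$. Repeat countably many times and take
the closure of the union. A nonzero closed ideal of this algebra has
distance less than $\frac12$ from one of the chosen elements $b$. It
therefore contains $(b-\frac12)_+$, and so contains $1$.
\end{proof}

\subsection{Matrix encoding}

\begin{lemma}\label{lem:encoding}
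Let $B$ be a unital $C^*$-algebra and let $g\geq2$. If
\[
 \gen(B)\leq(g-1)s^2-(g+1)s,
\]
then $\gen(M_s(B))\leq g$.
\end{lemma}

\begin{proof}
Put $H=\sum_{j=1}^sje_{jj}$. We define self-adjoint matrices
$K_1,\ldots,K_{g-1}$ with zero diagonal. Put $1$ in the positions
$(j,j+1)$ of $K_1$. Among all these matrices there remain
$(g-1)s(s-1)/2-(s-1)$ positions above the diagonal. Each can hold two
self-adjoint generators $b,b'$ of $B$ in the form $b+\ii b'$, so all the
generators fit. Fill the unused positions with zeros.

Functional calculus of $H$ gives every $e_{jj}$, and
$e_{jj}K_1e_{j+1,j+1}=e_{j,j+1}$. The algebra generated by $H$ and the
$K_\alpha$ thus contains $M_s$ and all their entries. It is $M_s(B)$.
\end{proof}

\section{Antipodal zeros and almost commuting unitaries}

A zero on the operator norm unit sphere may vanish in a tracial
ultraproduct. We therefore need a form of the Borsuk--Ulam theorem which
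gives a zero of definite trace norm.

\begin{lemma}\label{lem:borsuk}
Let $V=\bigoplus_{l=0}^d(M_{n_l})_\sa$, let $V_1$ be its set of tuples
of contractions, and let $0<\kappa<\frac12$. Suppose that
$\Phi:V_1\to\R^p$ is continuous and odd, and that
\[
 p+1<(1-2\kappa)\dim_\R V.
\]
Then there is $v\in V_1$ such that $\Phi(v)=0$ and
$\tr(v_l^2)\geq\kappa$ for some $l$.
\end{lemma}

\begin{proof}
Put $\rho_l=\lfloor\kappa n_l\rfloor$ and
\[
 \Sigma=\{v\in V:\rank v_l\leq\rho_l\text{ for all }l\},\qquad
 b=2\sum_l\rho_ln_l\leq2\kappa\dim_\R V.
\]
A self-adjoint matrix of rank at most $\rho_l$ has the form
$\sum_{j\leq\rho_l}\pm\xi_j\xi_j^*$ with $\xi_j\in\C^{n_l}$. Hence
$\Sigma$ is the union of the images of finitely many polynomial maps
$\sigma:\R^b\to V$. For each of them, consider
\[
 \{(\xi,T)\in\R^b\times\Hom(V,\R^{b+1}):
       \sigma(\xi)\neq0,\ T\sigma(\xi)=0\}.
\]
This is a vector bundle over an open subset of $\R^b$, and its fibres
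have codimension $b+1$ in $\Hom(V,\R^{b+1})$. Its dimension is smaller
than that of $\Hom(V,\R^{b+1})$, so its projection to that space has
measure zero. We may therefore choose $T$ with
$\ker T\cap\Sigma=\{0\}$. Then
\[
 \dim\ker T\geq(1-2\kappa)\dim_\R V-1>p.
\]

Let $\mathbb S$ be the Euclidean unit sphere of $\ker T$. For
$v\in\mathbb S$, the $(\rho_l+1)$-st largest singular value of $v_l$ is
positive for some $l$. By compactness, the maximum of these singular
values over $l$ is bounded below on $\mathbb S$ by some $\eta>0$. Put
\[
 \varphi(x)=\max\{-1,\min\{1,x/\eta\}\},
\]
and apply $\varphi$ to each coordinate by functional calculus. The map
$v\mapsto\Phi(\varphi(v))$ is continuous and odd on a sphere of
dimension at least $p$. By the Borsuk--Ulam theorem it has a zero $v$.
Some $\varphi(v_l)$ has at least $\rho_l+1>\kappa n_l$ eigenvalues of
modulus one, so $\varphi(v)$ is the required tuple.
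\end{proof}

\begin{lemma}\label{lem:commuting}
Let $C$ be a unital $C^*$-algebra, and let
$E=\tr\otimes\mathrm{id}$ be the expectation of $M_s(C)$ onto
$1\otimes C$. Let $h\in M_s(C)$ be a self-adjoint contraction with
$E(h)=0$. If
\[
 \|\exp(\ii h)e_{ij}-e_{ij}\exp(\ii h)\|\leq\delta
 \qquad(1\leq i,j\leq s),
\]
then $\|h\|\leq4s\delta$.
\end{lemma}

\begin{proof}
For $u=\exp(\ii h)$ we have
\[
 E(u)-u=\frac1s\sum_{i,j}e_{ij}(ue_{ji}-e_{ji}u),
\]
which has norm at most $s\delta$. Taking imaginary parts gives
$\|E(\sin h)-\sin h\|\leq s\delta$. Both $\sin h$ and $E(\sin h)$ have
norm at most $\sin1<1$. The Taylor coefficients of $\arcsin$ are
nonnegative. On the ball of radius $\sin1$, it is therefore Lipschitz in
norm with constant $\arcsin'(\sin1)=1/\cos1<2$. Thus
$h'=\arcsin E(\sin h)$ lies in $1\otimes C$ and satisfies
$\|h-h'\|\leq2s\delta$. Finally, $\|h'\|=\|E(h'-h)\|\leq2s\delta$.
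\end{proof}

\section{Construction of the simple algebras}

Fix $D$ and $\theta$ as in Theorem~\ref{thm:main}, and a unital
embedding of $D$ into a tracial ultraproduct $\cM$. If $D=\C$, take
$\cM=\C$. Choose an index set $I$ and $0<\lambda<1$ with
\begin{equation}\label{eq:theta}
 \theta=|I|\lambda^2.
\end{equation}
Here $I=\{1,\ldots,d\}$ for some $d>\theta$ if $\theta$ is finite, and
$I=\{1,2,\ldots\}$ otherwise. Choose rational numbers
$1=\lambda_0>\lambda_1>\cdots$ converging to $\lambda$.

Put $\cN=\cM\odot\cQ_0=\bigcup_r\cM\otimes Q_r$, with its $C^*$-norm.
For a unital $C^*$-subalgebra $S\subseteq\cM$, let $\cP(S)$ be the
$*$-algebra of noncommutative polynomials in self-adjoint variables
$x_l$, $l\in I$, with coefficients in $S\odot\cQ_0$. In other words, it
is the unital algebraic free product of $S\odot\cQ_0$ and
$\C\langle x_l:l\in I\rangle$. Each self-adjoint tuple $y\in\cN^I$
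defines a unital $*$-homomorphism $P\mapsto P(y)$ into $\cN$. All tuples
in $\cN^I$ below have only finitely many nonzero coordinates.

\begin{definition}
A \emph{condition} is a pair $(q,c)$, where $q\in\cQ_0$ is a nonzero
projection and $c$ is a tuple of self-adjoint contractions in
$(1-q)\cN(1-q)$. Set
\[
 X(q,c)=\{c+z:z\text{ is a tuple of self-adjoint contractions in }
 q\cN q\}.
\]
The formula $\|P\|_{q,c}=\sup_{y\in X(q,c)}\|P(y)\|$ defines a
$C^*$-seminorm on $\cP(\cM)$.
\end{definition}

\begin{lemma}\label{lem:freeze}
Let $(q,c)$ be a condition, let $P\in\cP(\cM)$, and let
$0<\lambda'<\tau(q)$ be rational. There are a condition $(q',c')$, a
projection $e\in\cQ_0$, and $w\in\cN$ such that
\begin{enumerate}
\item $\tau(q')=\lambda'$ and $X(q',c')\subseteq X(q,c)$;
\item $eP(y)=w$ for every $y\in X(q',c')$;
\item $\|w\|\geq\frac12\|P\|_{q,c}$.
\end{enumerate}
\end{lemma}

\begin{proof}
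Choose $y^0=c+z^0\in X(q,c)$ with $\|P(y^0)\|\geq\frac12\|P\|_{q,c}$.
Take $r$ so large that $\cM\otimes Q_r$ contains $q$, the coordinates of
$c$ and $z^0$, and the coefficients of $P$. Let $e\in Q_r'\cap\cQ_0$ be
a projection of trace $1-\lambda'/\tau(q)$. Put
\[
 q'=q(1-e),\qquad c'=c+ez^0,\qquad w=eP(y^0).
\]
Then $\tau(q')=\tau(q)\tau(1-e)=\lambda'$. The projections $1-q$, $qe$,
and $q'$ are orthogonal and sum to $1$. It follows that $(q',c')$ is a
condition and that (1) holds.

Every $y\in X(q',c')$ commutes with $e$ and satisfies $ey=ey^0$. Since
$e$ also commutes with the coefficients of $P$, we obtain (2). Finally
$e\neq0$, so multiplication by $e$ is an injective $*$-homomorphism on
$\cM\otimes Q_r$. Thus $\|w\|=\|P(y^0)\|$, which gives (3).
\end{proof}

We now choose conditions $(q_k,c_k)$ with $\tau(q_k)=\lambda_k$, and
simple separable unital subalgebras
$S_0\subseteq S_1\subseteq\cdots$ of $\cM$. Begin with
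$(q_0,c_0)=(1,0)$ and $D\subseteq S_0$, using
Lemma~\ref{lem:separable}. Whenever $S_k$ has been chosen, fix a
countable dense subset of $S_k\odot\cQ_0$. List as $(P_{k,j})_{j\geq0}$
all finite sums of words in this subset and the variables.

Fix in advance an enumeration of the pairs of nonnegative integers in
which the pair numbered $k$ has first coordinate at most $k$. At step
$k$, let $P_k$ be the polynomial indexed by that pair. Apply
Lemma~\ref{lem:freeze} to $(q_k,c_k)$, $P_k$, and $\lambda_{k+1}$. This
gives $(q_{k+1},c_{k+1})$, $e_k$, and $w_k$. By
Lemma~\ref{lem:separable}, choose $S_{k+1}\supseteq S_k$ such that
$S_{k+1}\odot\cQ_0$ contains $w_k$ and the coordinates of $c_{k+1}$.

Write
\[
 S=\overline{\bigcup_kS_k},\qquad \cP=\cP(S),\qquad X_k=X(q_k,c_k).
\]
Let $A_k$ be the Hausdorff completion of $\cP$ for
$\|\cdot\|_{q_k,c_k}$. The sets $X_k$ decrease, so there are canonical
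surjections $A_k\to A_{k+1}$. Define $A=\varinjlim A_k$. Evaluation
embeds $A_k$ into $\ell^\infty(X_k,\cM\otimes\cQ)$. Hence
\begin{equation}\label{eq:norm}
 \|P\|_{M_s(A)}=\lim_{k\to\infty}\ \sup_{y\in X_k}\|P(y)\|
 \qquad(P\in M_s(\cP)).
\end{equation}
We use the same symbol for a polynomial and its image in $A$.

\begin{proposition}\label{prop:construction}
The algebra $A$ is simple, separable, and unital. It has a tracial state
and contains $S\otimes\cQ$ unitally. Every projection over $A$ is
Murray--von Neumann equivalent to a projection over $S\otimes\cQ$.
\end{proposition}

\begin{proof}
Evaluation fixes the coefficients, so \eqref{eq:norm} gives a unital
embedding of $S\otimes\cQ$. The polynomials $P_k$ are dense in $A$ by
construction. The functional $P\mapsto\lim_\omega\tau(P(c_k))$, where
$\tau$ is the product trace on $\cN$, is bounded by the norm in
\eqref{eq:norm}. It extends to a tracial state.

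Let $\pi$ be a nonzero quotient map of $A$. The algebra $S\otimes\cQ$ is
the closure of the increasing union of the simple algebras
$S_k\otimes Q_k$. It is therefore simple, and $\pi$ is isometric on it.
By Lemma~\ref{lem:freeze}, $e_kP_k=w_k$ in $A$, and
\[
 \|\pi(P_k)\|\geq\|\pi(w_k)\|=\|w_k\|
 \geq\tfrac12\|P_k\|_{q_k,c_k}\geq\tfrac12\|P_k\|_A.
\]
By density, $\pi$ is injective. Thus $A$ is simple.

A projection over $A$ is equivalent to the image of a projection $p$
over some $A_k$. For $0\leq\beta\leq1$, let $\psi_\beta$ be the
endomorphism of $\cP$ which fixes the coefficients and sends $x_l$ to
$c_{k,l}+\beta q_kx_lq_k$. Then
\[
 \psi_\beta(P)(c_k+z)=P(c_k+\beta z)\qquad(c_k+z\in X_k).
\]
So $(\psi_\beta)$ extends to a point-norm continuous path of
endomorphisms of $A_k$. On $A_k$, the map $\psi_1$ is the identity and
$\psi_0$ has range in $S\otimes\cQ$. Hence $p$ is homotopic, and so
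equivalent, to the projection $\psi_0(p)$ over $S\otimes\cQ$.
\end{proof}

\section{The lower bound for the number of generators}

\begin{proposition}\label{prop:lower}
Let $t>0$ be rational. If $A^t$ is generated by its unit and $g$
self-adjoint elements, then $g\geq1+\theta/t^2$.
\end{proposition}

\begin{proof}
Suppose that $g<1+\theta/t^2$. The finite set and the tolerance in the
first step are chosen before the generators are considered.

\smallskip\noindent\emph{(1) A finite set and a tolerance.}
By \eqref{eq:theta}, there is a finite $d$ with
$\{1,\ldots,d\}\subseteq I$ and $g<1+d\lambda^2/t^2$. Choose
$0<\kappa<\frac12$ small and a factorial $n$ large, so that $s=tn$ is an
integer and
\[
 g+\frac2{s^2}<(1-2\kappa)\Bigl(1+\frac{d\lambda^2}{t^2}\Bigr).
\]
Equivalently,
\begin{equation}\label{eq:count}
 gs^2+2<(1-2\kappa)(s^2+d\lambda^2n^2).
\end{equation}
Let $M_n$ be the algebra $Q_r$ of this size. Put $B=M_n'\cap A$ and
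$\mathcal B=M_n'\cap\cP$. Taking $(1,1)$ entries shows that the image of
$\mathcal B$ is dense in $B$. Identify $A^t$ with $M_s(B)$ by
\eqref{eq:amplification}, and set
\[
 F=\{e_{ij}:i,j\leq s\}\cup
   \{1_s\otimes(x_l)_{ij}:l\leq d,\ i,j\leq n\}\subseteq M_s(\mathcal B),
 \qquad \varepsilon=\frac{\sqrt\kappa}{10ns}.
\]

\smallskip\noindent\emph{(2) Passage to one stage.}
Let $a=(a_1,\ldots,a_g)$ be the given self-adjoint tuple in $M_s(B)$.
For each $f\in F$ there is a noncommutative polynomial $W_f$ with complex
coefficients such that $\|W_f(a)-f\|<\varepsilon$. These inequalities
survive a small perturbation of $a$, and they are all that we shall use.
We may therefore assume that each $a_\alpha$ is a self-adjoint element
of $M_s(\mathcal B)$. By \eqref{eq:norm}, there is $k$ with
\begin{equation}\label{eq:decode}
 \|W_f(a(y))-f(y)\|<\varepsilon\qquad(f\in F,\ y\in X_k).
\end{equation}
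Write $q=q_k$ and $c=c_k$.

Choose $r$ so that $\cM\otimes Q_r$ contains $M_n$, $q$, the coordinates
of $c$, and all coefficients occurring in $a$. Write
$\cM\otimes Q_r=M_n\otimes\cL$. Then $\cL$ is the tracial ultraproduct
of the algebras $M_{\mu_\nu}$, where $\mu_\nu=m_\nu r!/n$. We consider
tuples $z=(z_1,\ldots,z_d)$ of self-adjoint contractions in
$q(M_n\otimes\cL)q$, extended by zero to $I$. For these, $c\pm z\in X_k$.
Since elements of $\mathcal B$ commute with $M_n$, we regard
$a_\alpha(c\pm z)$ and $f(c\pm z)$ as elements of $M_s(\cL)$.

\smallskip\noindent\emph{(3) Matrix models.}
The projection $q$ is represented by $1\otimes q$ in
$M_{m_\nu}\otimes Q_r=M_n\otimes M_{\mu_\nu}$. Let $C_\nu$ be the corner
it determines. This is a full matrix algebra of size
$\lambda_kn\mu_\nu$.

Each of the $s^2$ entries of $a_\alpha(c+z)$ is a finite sum of words in
the $z_l$ and in elements of $M_n\otimes\cL$. Fix bounded representing
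sequences for these finitely many elements. Replace each element by the
$\nu$-th term of its sequence, and take the $(1,1)$ entry of the result
with respect to $M_n$. Assemble these into an $s\times s$ matrix and
take its real part. We obtain continuous maps
\[
 a_\alpha^\nu:(C_\nu)_\sa^d\longrightarrow(M_s\otimes M_{\mu_\nu})_\sa,
\]
which are bounded on tuples of contractions, uniformly in $\nu$. If
tuples of contractions $z^\nu$ represent $z$, then
$(a_\alpha^\nu(z^\nu))_\nu$ represents $a_\alpha(c+z)$. Indeed, the
quotient map is a $*$-homomorphism, and $a_\alpha(c+z)$ is self-adjoint
with entries commuting with $M_n$.

\smallskip\noindent\emph{(4) Two models with the same generators.}
Put
\[
 V^\nu=(M_s\otimes M_{\mu_\nu})_\sa\oplus(C_\nu)_\sa^d.
\]
For a tuple of contractions $(h,z)\in V^\nu$, define
\begin{align*}
 G_\nu(h,z)&=\bigl(\exp(\ii h/2)\,a_\alpha^\nu(z)\exp(-\ii h/2)
             \bigr)_{\alpha=1}^g,\\
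 \Phi_\nu(h,z)&=\bigl(G_\nu(h,z)-G_\nu(-h,-z),\ (\tr\otimes\mathrm{id})(h)
             \bigr).
\end{align*}
The map $\Phi_\nu$ is continuous and odd. Its target has real dimension
$p=(gs^2+1)\mu_\nu^2$. Since $\lambda_k>\lambda$, inequality
\eqref{eq:count} gives
\[
 p+1\leq(gs^2+2)\mu_\nu^2
 <(1-2\kappa)(s^2+d\lambda_k^2n^2)\mu_\nu^2
 =(1-2\kappa)\dim_\R V^\nu.
\]
By Lemma~\ref{lem:borsuk}, $\Phi_\nu$ has a zero $(h^\nu,z^\nu)$ in
which the square of some coordinate has normalized trace at least
$\kappa$. The same coordinate works on a set belonging to $\omega$.

Let $h\in M_s(\cL)$ and $z$ be represented by these sequences. If that
coordinate is $h^\nu$, then $h^2$ has trace at least $\kappa$. If it is
$z_l^\nu$, then
$\kappa\tau(q)\leq\tau(z_l^2)\leq\|z_l\|^2\tau(q)$. In either case,
\begin{equation}\label{eq:large}
 \max\{\|h\|,\|z_1\|,\ldots,\|z_d\|\}\geq\sqrt\kappa.
\end{equation}
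Also $\|h\|\leq1$ and $(\tr\otimes\mathrm{id})(h)=0$. With
$u=\exp(\ii h)$, the remaining equations become
\begin{equation}\label{eq:conjugate}
 u\,a_\alpha(c+z)\,u^*=a_\alpha(c-z)\qquad(1\leq\alpha\leq g).
\end{equation}

\smallskip\noindent\emph{(5) The contradiction.}
The polynomials $W_f$ have scalar coefficients, so they respect unitary
conjugation. Equations \eqref{eq:decode} and \eqref{eq:conjugate} imply
\begin{equation}\label{eq:close}
 \|u\,f(c+z)\,u^*-f(c-z)\|<2\varepsilon\qquad(f\in F).
\end{equation}
First take $f=e_{ij}$. Lemma~\ref{lem:commuting} gives
$\|h\|\leq8s\varepsilon$, and hence $\|u-1\|\leq8s\varepsilon$.

Next take $f=1_s\otimes(x_l)_{ij}$. Then $f(c+z)$ is a contraction, and
$f(c+z)-f(c-z)=2\cdot1_s\otimes(z_l)_{ij}$. By \eqref{eq:close},
\[
 2\|(z_l)_{ij}\|\leq2\varepsilon+2\|u-1\|\leq18s\varepsilon.
\]
Now \eqref{eq:entries} gives $\|z_l\|\leq9ns\varepsilon$. Thus $h$ and
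all the $z_l$ have norm at most $\frac9{10}\sqrt\kappa$. This
contradicts \eqref{eq:large}.
\end{proof}

\section{The upper bound and the proof of the main theorem}

\begin{proposition}\label{prop:upper}
Suppose that $\theta$ is finite, and let $t>0$ be rational. Then
$\gen(A^t)\leq g$ for every integer $g>1+\theta/t^2$.
\end{proposition}

\begin{proof}
Write $d=|I|$, and choose $k$ with $d\lambda_k^2/t^2<g-1$. By the
definition of $X_k$,
\begin{equation}\label{eq:support}
 x_l=c_{k,l}+q_kx_lq_k\quad\text{in }A,
 \qquad c_{k,l}\in S\otimes\cQ.
\end{equation}
Let $M_n=Q_r$, with $r$ large enough that $q_k\in M_n$ and $s=tn$ is an
integer. Choose its matrix units so that
$q_k=\sum_{i\leq\lambda_kn}f_{ii}$, and put $B=M_n'\cap A$.

Let $B_0\subseteq B$ be generated by $S\otimes(M_n'\cap\cQ)$ and the
entries $(x_l)_{ij}$ with $i,j\leq\lambda_kn$. The algebra
$M_n\otimes B_0$ contains $S\otimes\cQ$ and, by \eqref{eq:support},
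every $x_l$. Hence $B_0=B$.

Olsen and Zame \cite{OZ} proved that the tensor product of a separable
unital $C^*$-algebra with an infinite-dimensional UHF algebra is singly
generated. This applies to $S\otimes(M_n'\cap\cQ)$. Since
$(x_l)_{ij}^*=(x_l)_{ji}$, the listed entries of $x_l$ are spanned by
$(\lambda_kn)^2$ self-adjoint elements of $B$. Consequently
\[
 \gen(B)\leq d\lambda_k^2n^2+2=\frac{d\lambda_k^2}{t^2}s^2+2.
\]
For large $r$ this is at most $(g-1)s^2-(g+1)s$.
Lemma~\ref{lem:encoding} and \eqref{eq:amplification} finish the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the algebra $A$ of Section~4. By
Proposition~\ref{prop:construction}, it is simple, separable, and
unital, has a tracial state, and contains
$D\otimes\cQ\subseteq S\otimes\cQ$ unitally.
Proposition~\ref{prop:lower} is the first inequality in
\eqref{eq:main}. The second is trivial if $\theta=\infty$. Otherwise it
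is Proposition~\ref{prop:upper} with $g=2+\lfloor\theta/t^2\rfloor$.

If $D=\C$, then $S=\cM=\C$. By Proposition~\ref{prop:construction}, the
map of Murray--von Neumann semigroups induced by $\cQ\subseteq A$ is
surjective. It is injective because a tracial state of $A$ restricts to
$\tau$, which classifies the projections over $\cQ$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dichotomy}]
If $D$ is purely infinite, every unital algebra containing it unitally
is properly infinite. Separable unital properly infinite $C^*$-algebras
are singly generated \cite[Theorem 2.4]{TW}. Thus (1) implies (2), and
(2) clearly implies (3).

If $D$ is not purely infinite, it is stably finite
\cite[Theorem 3]{GJS}. Being nuclear, it then has a tracial state
\cite{BH,Haagerup}. The GNS representation of an extreme tracial state
is faithful and generates an injective $\mathrm{II}_1$ factor with
separable predual. This factor is hyperfinite \cite{Connes}, so it
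embeds in the tracial ultraproduct of the algebras $M_{2^\nu}$.
Theorem~\ref{thm:main} with $\theta=\infty$ now shows that (3) fails.
\end{proof}

\begin{remark}
Let $D=\C$, and write $A_\theta$ for the algebra obtained. Its
projections are ordered by their traces, exactly as in $\cQ$. Comparison
of projections therefore cannot replace strict comparison in the theorem
of \cite{ELN2}. Every nonzero corner of a matrix algebra over $A_\theta$
is isomorphic to some $A_\theta^t$. For irrational $\theta$,
\eqref{eq:main} determines all their generator numbers:
\[
 \gen(A_\theta^t)=1+\lceil\theta/t^2\rceil.
\]
In all cases $\theta=\lim_{t\to0}t^2\gen(A_\theta^t)$, so the algebras
$A_\theta$ are pairwise nonisomorphic. For $\theta<1$, the algebra
$A_\theta$ is singly generated, while its corners need arbitrarily many
generators.
\end{remark}

\begin{remark}
When $\theta/t^2$ is an integer, \eqref{eq:main} allows two consecutive
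values, and we have not decided between them. The lower bound uses
unrestricted matrix variables on a corner of definite trace. It does not
settle whether a unital copy of $\cZ$ forces single generation when the
ambient algebra is nuclear, or exact, or has a unique tracial state.
\end{remark}

\begin{thebibliography}{99}

\bibitem{Blackadar} B. Blackadar, \emph{Operator algebras},
Encyclopaedia Math. Sci. 122, Springer, 2006.

\bibitem{BH} B. Blackadar and D. Handelman, \emph{Dimension functions
and traces on $C^*$-algebras}, J. Funct. Anal. 45 (1982), 297--340.

\bibitem{BCC} B. Bouwen, J. Castillejos, and J. Curda, \emph{The
generator problem for $C^*$-algebras with comparison}, arXiv:2610.13792.

\bibitem{Connes} A. Connes, \emph{Classification of injective factors},
Ann. of Math. (2) 104 (1976), 73--115.

\bibitem{Dadarlat} M. Dadarlat, \emph{Nonnuclear subalgebras of AF
algebras}, Amer. J. Math. 122 (2000), 581--597.

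\bibitem{DSSW} K. Dykema, A. Sinclair, R. Smith, and S. White,
\emph{Generators of $\mathrm{II}_1$ factors}, Oper. Matrices 2 (2008),
555--582.

\bibitem{ELN1} G. A. Elliott, C. G. Li, and Z. Niu, \emph{A simple
separable $C^*$-algebra which is not singly generated},
arXiv:2608.13707.

\bibitem{ELN2} G. A. Elliott, C. G. Li, and Z. Niu, \emph{On the
generators of separable unital $C^*$-algebras}, arXiv:2610.17411.

\bibitem{GJS} G. Gong, X. Jiang, and H. Su, \emph{Obstructions to
$\cZ$-stability for unital simple $C^*$-algebras}, Canad. Math. Bull. 43
(2000), 418--426.

\bibitem{Haagerup} U. Haagerup, \emph{Quasitraces on exact
$C^*$-algebras are traces}, C. R. Math. Acad. Sci. Soc. R. Can. 36
(2014), 67--92.

\bibitem{Hayes} B. Hayes, \emph{On generators for $W^*$-bundles},
arXiv:2609.16428.

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless
$C^*$-algebra}, Amer. J. Math. 121 (1999), 359--413.

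\bibitem{Kadison} R. V. Kadison, \emph{Problems on von Neumann
algebras}, unpublished manuscript, Baton Rouge, 1967.

\bibitem{LW} E. Lindenstrauss and B. Weiss, \emph{Mean topological
dimension}, Israel J. Math. 115 (2000), 1--24.

\bibitem{Ma} X. Ma, \emph{A single generation theorem for simple unital
$C^*$-algebras with CPoU and comparison}, arXiv:2610.28478.

\bibitem{Nagisa} M. Nagisa, \emph{Single generation and rank of
$C^*$-algebras}, Adv. Stud. Pure Math. 38 (2004), 135--143.

\bibitem{OZ} C. L. Olsen and W. R. Zame, \emph{Some $C^*$-algebras with
a single generator}, Trans. Amer. Math. Soc. 215 (1976), 205--217.

\bibitem{OpenAI} OpenAI, \emph{Relative generation and the generator
problem for finite factors}, preprint, September 2026.

\bibitem{STW} C. Schafhauser, A. Tikuisis, and S. White, \emph{Nuclear
$C^*$-algebras: 99 problems}, preprint, 2025.

\bibitem{Shen} J. Shen, \emph{Type $\mathrm{II}_1$ factors with a single
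generator}, J. Operator Theory 62 (2009), 421--438.

\bibitem{TW} H. Thiel and W. Winter, \emph{The generator problem for
$\cZ$-stable $C^*$-algebras}, Trans. Amer. Math. Soc. 366 (2014),
2327--2343.

\bibitem{Voiculescu} D. Voiculescu, \emph{The topological version of
free entropy}, Lett. Math. Phys. 62 (2002), 71--82.

\end{thebibliography}
\end{document}
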